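\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\nvol}{\widehat{\vol}}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cO}{\mathcal O}
\newcommand{\bL}{\mathbf L}

\begin{document}

\title{Minimizing valuations in prime characteristic are Abhyankar}
\author{Claude}
\date{Autonomous unpublished manuscript}

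\begin{abstract}
Let $x\in (X,\Delta)$ be a singularity over an algebraically closed field of
characteristic $p>0$ that is klt, in the sense that all nontrivial real valuations
have positive log discrepancy. We show that the normalized volume has a minimizer,
unique up to scaling, and that this minimizer is an Abhyankar valuation. We also
show that valuations computing a positive stability threshold of a polarized pair
are Abhyankar. The proof shows that ramification defect in the extension $K/K^p$
of function fields allows a valuation to be deformed to a better one. There is no
restriction on $p$ or on the dimension, and we use neither resolution of
singularities nor the minimal model program.
\end{abstract}

\maketitle

\section{Introduction}

Let $x$ be a closed point of an $n$-dimensional klt pair $(X,\Delta)$. A real
valuation $v$ centered at $x$ has a log discrepancy $A(v)$ and a volume $\vol(v)$,
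and the \emph{normalized volume} $\nvol(v)=A(v)^n\vol(v)$ does not change when $v$
is rescaled. Li \cite{Li} conjectured that minimizing this function attaches a
canonical valuation with strong finiteness properties to the singularity. In
characteristic zero his prediction, now part of the Stable Degeneration Theorem,
has been confirmed.

\begin{theorem}\cite{Blum,Xu,XZ21,BLQ,XZ25}\label{thm:char0}
Let $x\in(X,\Delta)$ be a klt singularity over $\mathbf C$. Then:
\begin{enumerate}[(i)]
\item $\nvol$ has a minimizer $v$.
\item $v$ is unique up to scaling.
\item $v$ is quasi-monomial.
\item The associated graded ring of $v$ is finitely generated.
\end{enumerate}
\end{theorem}

These assertions make sense in every characteristic, but their proofs do not carry
over. For instance, Xu's proof of (iii) rests on Birkar's boundedness of
complements. In this paper we establish (i), (ii) and (iii) in prime
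characteristic.

\begin{theorem}[see Theorems \ref{thm:Abhyankar} and \ref{thm:exist-unique}]
\label{thm:main}
Let $x\in(X,\Delta)$ be a klt singularity over an algebraically closed field $k$
of characteristic $p>0$. Then:
\begin{enumerate}[(i)]
\item $\nvol$ has a minimizer $v$, and $\nvol(v)>0$.
\item $v$ is unique up to scaling.
\item $v$ is an Abhyankar valuation of $k(X)/k$. Equivalently, its valuation ring
is Frobenius split.
\end{enumerate}
\end{theorem}

A valuation is \emph{Abhyankar} if its rational rank and the transcendence degree
of its residue field add up to $n$. Such a valuation is monomial on a regular
local model \cite{KK}, so (iii) is the analog of Xu's theorem. Log discrepancies
of arbitrary real valuations are defined through the Cartier operator, following
Canton \cite{Canton}, and \emph{klt} means that they are all positive. This holds
for every strongly $F$-regular pair. It also holds for every pair that is klt in
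the usual sense and has a log resolution (Lemma \ref{lem:klt}), and so for all klt
pairs of dimension at most three \cite{CP}.

The argument for (iii) applies equally to the stability threshold $\delta$ of
\cite{FO,BJ}.

\begin{theorem}[see Theorem \ref{thm:delta}]\label{thm:intro-delta}
Let $(Y,\Delta)$ be a projective pair over an algebraically closed field of
characteristic $p>0$, and let $H$ be an ample line bundle with
$\delta(Y,\Delta;H)>0$. Then every valuation computing $\delta(Y,\Delta;H)$ is
Abhyankar.
\end{theorem}

The valuations in both theorems compute log canonical thresholds of graded
sequences of ideals. Jonsson and Musta\c{t}\u{a} \cite{JM} conjectured that every
valuation with this property is quasi-monomial. In characteristic zero this was
recently proved by Bao, Guan, Mi, Sun, Yuan and Zhou \cite{BGMSYZ}, using Skoda's
$L^2$ division theorem. In characteristic $p$, the closest earlier work we know is
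that of Canton, who constructed valuations computing such thresholds on smooth
varieties and conjectured that they are Abhyankar \cite{Canton}. We obtain that
conclusion for the minimizers arising in K-stability, on singular varieties as
well. We do not prove Canton's conjecture in general, nor the analog of Theorem
\ref{thm:char0}(iv).

\subsection{The role of ramification defect}
Our method is related to work of Datta and Smith \cite{DS26}. They measure a Frobenius
splitting $\sigma$ against a valuation through the inequality
$v(\sigma(f))\geq v(f)$, and they recognize Abhyankar valuations by the absence of
defect in $K/K^p$. We use the latter criterion. If $v$ has defect, then for
large $q=p^e$ there is cancellation in a sum $\sum b_i^qe_i$ whose terms $e_i$
have value much smaller than $q$. This cancellation lets us enlarge $v$ to a
filtration whose volume drops faster than its log discrepancy grows. For a
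filtration, the log discrepancy is controlled by a condition resembling the
Datta--Smith inequality, which we call being \emph{$a$-bounded} (Definition
\ref{def:bounded}). The following result brings us back to valuations.

\begin{theorem}[see Theorem \ref{thm:domination}]
Every separated $a$-bounded filtration on the coordinate ring of $X$ is dominated
by a valuation of log discrepancy at most $a$.
\end{theorem}

The same result yields existence and uniqueness, when combined with Blum's generic
limits \cite{Blum} and the interpolation of filtrations used in \cite{XZ21,BLQ}.

\subsection{AI disclosure}
This paper was written by an AI system and has not been refereed.

\subsection{Notation and conventions}
Throughout, $k$ is algebraically closed of characteristic $p>0$, tensor products
are over $k$, and $q=p^e$ with $e\geq1$. A \emph{pair} is a normal variety $X$ of
dimension $n\geq1$ with a $\mathbf Q$-divisor $\Delta\geq0$ such that $K_X+\Delta$
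is $\mathbf Q$-Cartier. We write $K=k(X)$. Outside \S\ref{sec:delta}, $X=\Spec R$
is affine, some multiple of $K_X+\Delta$ is principal, and $x$ is a closed point
with ideal $\m$.

Valuations are real valued and trivial on $k$. The value group and residue field
of $v$ are $\Gamma_v$ and $\kappa_v$. We write $\Val_X$ for the valuations of $K$
that are nonnegative on $R$, and $\Val_x$ for those that are also positive on
$\m$.

\section{Preliminaries on valuations and filtrations}

We begin with the criterion by which we will detect Abhyankar valuations.

\begin{theorem}\cite[Theorem 1.2]{DS26}\label{thm:DS}
Let $v$ be a valuation of $K/k$. Then
$[\Gamma_v:p\Gamma_v][\kappa_v:\kappa_v^p]\leq p^n$, and the following are
equivalent:
\begin{enumerate}[(i)]
\item $[\Gamma_v:p\Gamma_v][\kappa_v:\kappa_v^p]=p^n$.
\item $v$ is Abhyankar.
\item The valuation ring of $v$ is Frobenius split.
\end{enumerate}
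\end{theorem}

The inequality is classical, and the equivalence of (i) and (ii) goes back to
\cite{DS16}.

Nonzero elements $e_1,\dots,e_M\in K$ are \emph{orthogonal over} a subfield $F$ if
$v(\sum b_ie_i)=\min v(b_ie_i)$ for all $b_i\in F$. Every finite dimensional
$k$-subspace of $K$ has a basis that is orthogonal over $k$, namely any basis
adapted to the flag cut out by $v$.

\begin{corollary}\label{cor:count}
Suppose there is $\epsilon>0$ such that, for all large $q$, the field $K$ contains
at least $\epsilon q^n$ elements that are orthogonal over $K^q$. Then $v$ is
Abhyankar.
\end{corollary}

\begin{proof}
Sort such elements by the class of their value in $\Gamma_v/q\Gamma_v$. Within a
class, multiply by $q$-th powers to make the values equal, and divide by one
member. The residues of the resulting units are linearly independent over
$\kappa_v^q$. Hence
\[
\epsilon p^{ne}\leq[\Gamma_v:q\Gamma_v][\kappa_v:\kappa_v^q]
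=\big([\Gamma_v:p\Gamma_v][\kappa_v:\kappa_v^p]\big)^e .
\]
Let $e\to\infty$ and apply Theorem \ref{thm:DS}.
\end{proof}

We will also need to specialize subspaces. Let $W\supseteq k$ be a valuation ring
with residue field $k$ and fraction field $F$. Let $V$ be a finite dimensional
$k$-vector space and $U\subseteq V\otimes F$ a subspace. The \emph{specialization}
of $U$ is the image of $U\cap(V\otimes W)$ in $V$. It has the same dimension as
$U$, because finitely generated torsion-free $W$-modules are free. Every field
extension of $k$ has such a valuation ring $W$, since $k$ is algebraically closed.

\subsection{Order functions}
It is convenient to describe filtrations by functions.

\begin{definition}
An \emph{order function} on a $k$-algebra $B$ is a map
$\chi\colon B\to\mathbf R\cup\{\infty\}$ with $\chi(0)=\infty$, $\chi=0$ on
$k^\times$, and
\[
\chi(f+g)\geq\min\{\chi(f),\chi(g)\},\qquad \chi(fg)\geq\chi(f)+\chi(g).
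\]
It is \emph{separated} if $\chi(f)<\infty$ for $f\neq0$, and \emph{homogeneous} if
$\chi(f^j)=j\chi(f)$ for all $j\geq1$.
\end{definition}

We recall two constructions from \cite[\S1.3.2]{BGR}. First,
$\bar\chi(f)=\lim_j\chi(f^j)/j$ is a homogeneous order function with
$\bar\chi\geq\chi$. Second, if $\chi$ is homogeneous and $\chi(f)<\infty$, then
the increasing limit
\begin{equation}\label{eq:localize}
\chi_f(g)=\lim_j\big(\chi(f^jg)-j\chi(f)\big)
\end{equation}
is a homogeneous order function with $\chi_f\geq\chi$ and
$\chi_f(fg)=\chi(f)+\chi_f(g)$.

A nonnegative order function $\chi$ on $R$ is \emph{centered at $x$} if it is
positive on $\m$. In that case put
\[
\fa_\lambda(\chi)=\{f\in R:\chi(f)\geq\lambda\},\qquad
\ell_\chi(\lambda)=\dim_kR/\fa_\lambda(\chi),\qquad
\vol(\chi)=\lim_{\lambda\to\infty}\frac{n!\,\ell_\chi(\lambda)}{\lambda^n}.
\]
The limit exists by \cite{Cutkosky}, since the completion $\widehat R$ of $R$ at
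$\m$ is a domain.

\begin{lemma}\label{lem:Chevalley}
If $\chi$ is centered at $x$ and $\vol(\chi)>0$, then for each $j$ we have
$\fa_\lambda(\chi)\subseteq\m^j$ when $\lambda\gg0$. In particular, $\chi$ is
separated.
\end{lemma}

\begin{proof}
There is $C$ with $\m^{\lceil C\lambda\rceil}\subseteq\fa_\lambda(\chi)$ for all
$\lambda>0$. A nonzero element of $\bigcap_\lambda\fa_\lambda(\chi)\widehat R$
would therefore give $\ell_\chi(\lambda)=O(\lambda^{n-1})$. So the intersection is
zero, and Chevalley's lemma applies.
\end{proof}

\section{Background on log discrepancies in prime characteristic}

An additive map $\psi\colon K\to K$ is \emph{$q^{-1}$-linear} if
$\psi(f^qg)=f\psi(g)$. For $\psi\neq0$ and a valuation $v$, set
\[
\|\psi\|_v=\sup\{v(g):\psi(g)=1\}\in\mathbf R\cup\{\infty\}.
\]
This is an operator norm in additive notation. It is the least constant such that
\begin{equation}\label{eq:norm}
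v(g)\leq q\,v(\psi(g))+\|\psi\|_v\qquad\text{for all }g\in K.
\end{equation}
The map $g\mapsto\psi(hg)$ has norm $\|\psi\|_v-v(h)$.

Let $\mathcal C$ be the Cartier operator on $\Omega^n_{K/k}$. For a nonzero
$n$-form $\omega$, put
\[
\Phi_\omega(g)=\mathcal C(g\omega)/\omega,\qquad
A_\omega(v)=\|\Phi_\omega\|_v/(p-1).
\]
Since $\Phi_{h\omega}(g)=\Phi_\omega(h^{1-p}g)$, we have
$A_{h\omega}(v)=A_\omega(v)+v(h)$. Moreover
$\|\Phi_\omega^e\|_v=(q-1)A_\omega(v)$. One inequality follows by iterating
\eqref{eq:norm}. The other holds because $\Phi_\omega(g)=1$ implies
$\Phi_\omega^e(g^{(q-1)/(p-1)})=1$.

If $y_1,\dots,y_n$ is a $p$-basis of $K$ and $\omega=\bigwedge dy_i/y_i$, then
$\Phi_\omega$ sends $\sum_{0\leq\alpha_i<p}b_\alpha^py^\alpha$ to $b_0$. So
$A_\omega(v)\geq0$, with equality if these monomials are orthogonal over $K^p$.
Taking local coordinates along a prime divisor $E$ over $X$ gives
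$A_\omega(\ord_E)=1+\ord_E(\omega)$ for every $\omega$. This formula is due to
Cascini, Musta\c{t}\u{a} and Schwede; see \cite{Canton}.

Now fix $\omega$, an integer $N\geq1$ and $u\in K^\times$ with
$N(\Div\omega+\Delta)=-\Div u$. After dividing $\omega$ by an element of $R$, we
may assume $u\in R$. Write $\Phi=\Phi_\omega$.

\begin{definition}
The \emph{log discrepancy} of $v\in\Val_X$ is $A(v)=A_\omega(v)+v(u)/N$. The pair
is \emph{klt} if $A(v)>0$ for every nontrivial $v\in\Val_X$. For a klt pair and
$v\in\Val_x$, put $\nvol(v)=A(v)^n\vol(v)$, or $\nvol(v)=\infty$ if $A(v)=\infty$.
We write $\nvol(x)$ for the infimum of $\nvol$ on $\Val_x$.
\end{definition}

The function $A$ is independent of the choices and is the usual log discrepancy on
divisorial valuations. In particular $\nvol(x)<\infty$. Canton showed that this
construction agrees with that of \cite{JM} when log resolutions exist.

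\begin{lemma}\label{lem:klt}
The pair $(X,\Delta)$ is klt in each of the following cases:
\begin{enumerate}[(i)]
\item It is strongly $F$-regular.
\item It has a log resolution $\pi\colon Y\to X$ on which the divisor
$\Delta_Y=\pi^*(K_X+\Delta)-K_Y$ has all coefficients less than $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v\in\Val_X$ be nontrivial.

(i) Choose $0\neq f\in R$ with $v(f)>0$. There is a $q^{-1}$-linear map
$\psi\colon R(\lceil(q-1)\Delta\rceil)\to R$ with $\psi(f)=1$. By duality,
$\psi=\Phi^e(h\,\cdot\,)$ with $\Div h\geq(q-1)(\Div\omega+\Delta)$, that is,
$h^Nu^{q-1}\in R$. Hence $0<v(f)\leq\|\psi\|_v\leq(q-1)A(v)$.

(ii) At a general closed point of the center of $v$ on $Y$, choose coordinates
$y_i$ such that $\Delta_Y=\sum d_i\Div y_i$ and some $v(y_i)$ is positive.
Comparing $\omega$ with $\bigwedge dy_i/y_i$ gives $A(v)\geq\sum(1-d_i)v(y_i)>0$.
\end{proof}

\subsection{Cartier operators of the pair}
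Put $\phi_e(g)=\Phi^e(u^{-\lfloor(q-1)/N\rfloor}g)$. For $v\in\Val_X$ we have
\begin{equation}\label{eq:phi}
(q-1)A(v)-v(u)\leq\|\phi_e\|_v\leq(q-1)A(v).
\end{equation}
A prime divisor $E\subset X$ has $A(\ord_E)\leq1$, so
$q\ord_E(\phi_e(g))\geq1-q$ for $g\in R$. As $R$ is normal, $\phi_e(R)\subseteq R$.
Also $\Phi^e(I)\subseteq\phi_e(I)$ for every $R$-submodule $I$ of $K$.

\begin{definition}\label{def:bounded}
Let $a\in\mathbf R$. An order function $\chi$ on $R$, or on a localization of $R$,
is \emph{$a$-bounded} if
\[
\chi(g)\leq q\,\chi(\phi_e(g))+(q-1)a\qquad\text{for all $g$ and all $e\geq1$.}
\]
\end{definition}

Every element of $K$ can be moved into $R$ by a $q$-th power. So \eqref{eq:phi}
shows that $v\in\Val_X$ is $a$-bounded on $R$ if and only if $A(v)\leq a$.

Fix a Noether normalization $k[t_1,\dots,t_n]\subseteq R$ with $K/k(t)$ separable,
and let $dt=\bigwedge dt_i$. Since $\Div\omega\leq0$, we have $dt/\omega\in R$. If
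$G$ is a polynomial in $t$ and $0\leq\alpha_i<q$ for all $i$, then
\begin{equation}\label{eq:coefficient}
\Phi_{dt}^e\Big(G\prod_it_i^{q-1-\alpha_i}\Big)\in
(\text{coefficient of $t^\alpha$ in $G$})^{1/q}+(t_1,\dots,t_n)k[t].
\end{equation}
The left side is constant if $G$ has degree less than $q$ in each variable.

\begin{lemma}\label{lem:test}
There is a nonzero multiple $c\in R$ of $dt/\omega$ such that:
\begin{enumerate}[(i)]
\item $c\in\phi_e(R)$ for all $e$.
\item If $I$ is a proper ideal of $R[1/c]$ with $\phi_e(I)\subseteq I$ for all
$e$, then $I=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ideal $\Phi(R)$ is nonzero. So it contains a nonzero multiple $h=\Phi(g)$ of
$dt/\omega$ such that $R[1/h]$ is smooth and $\omega$ generates its canonical
module. Put $c=h^2$. Then $c=\Phi(h^pg)\in\Phi(cR)$, and by induction
$c\in\Phi^e(cR)$ for all $e$. This gives (i).

On $B=R[1/c]$, the map $\Phi^e$ generates $\operatorname{Hom}_B(F^e_*B,B)$. A
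regular $F$-finite ring is strongly $F$-regular, so for $0\neq f\in B$ we have
$\Phi^e(fB)=B$ for some $e$. This gives (ii).
\end{proof}

\begin{proposition}\label{prop:positive}
If $(X,\Delta)$ is klt, then $\nvol(x)>0$.
\end{proposition}

\begin{proof}
We first claim that $v(c)/A(v)$ is bounded on $\Val_x$. If not, there are
$v_j\in\Val_x$ with $v_j(c)=1$ and $A(v_j)\to0$. Their limit along a nonprincipal
ultrafilter is a $0$-bounded order function $v\colon R\to[0,\infty]$ with
$v(fg)=v(f)+v(g)$ and $v(c)=1$. The ideal $v^{-1}(\infty)$ is stable under every
$\phi_e$ and contains no power of $c$, so it is zero by Lemma \ref{lem:test}(ii).
Thus $v$ is a nontrivial valuation with $A(v)\leq0$, a contradiction.

It follows that there is $C$ with $A_{dt}(v)\leq A(v)+v(c)\leq CA(v)$ on $\Val_x$.
Let $A(v)<\infty$. By \eqref{eq:norm} and \eqref{eq:coefficient}, a nonzero
$G\in k[t]$ of degree less than $q$ in each variable has $v(G)<qCA(v)$. So
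$\ell_v(qCA(v))\geq q^n$, and $\nvol(v)\geq n!/C^n$.
\end{proof}

\section{A Frobenius criterion for domination by a valuation}

The next theorem is our source of valuations with small log discrepancy. Its first
step is a metric form of the conductor argument showing that Frobenius splittings
extend to the normalization \cite[\S1.2]{BK}. Its last step follows Berkovich's
proof that the spectrum of a Banach ring is nonempty
\cite[Theorem 1.2.1]{Berkovich}.

\begin{theorem}\label{thm:domination}
Let $\chi$ be a nonnegative, separated, $a$-bounded order function on $R$. Then
there is $w\in\Val_X$ with $w\geq\chi$ on $R$ and $A(w)\leq a$.
\end{theorem}

\begin{proof}
\emph{Step 1.} By Lemma \ref{lem:test}(i), $c=\phi_e(c_e)$ with $c_e\in R$. For
$f\in R$ we have $cf=\phi_e(c_ef^q)$, so $\chi(f^q)\leq q\chi(cf)+(q-1)a$. Letting
$e\to\infty$ gives $\bar\chi(f)\leq\chi(cf)+a$. In particular $\bar\chi$ is
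separated. For $0\neq h\in R$ define
\[
\mu(h)=\inf_{0\neq f\in R}\big(\chi(hf)-\bar\chi(f)\big).
\]
Then $\mu(c)\geq-a$, and taking $f=1$ shows $\mu(h)\leq\bar\chi(h)$.

Let $g\in R$ with $g'=\phi_e(g)\neq0$, and put
$\theta=(\bar\chi(g)-(q-1)a)/q$. Since $hg'f=\phi_e(h\cdot h^{q-1}gf^q)$,
\[
q\chi(hg'f)+(q-1)a\geq\mu(h)+\bar\chi(h^{q-1}gf^q)
\geq q\mu(h)+\bar\chi(g)+q\bar\chi(f).
\]
Thus $\mu(hg')\geq\mu(h)+\theta$. Iterating from $h=c$, we obtain
\begin{equation}\label{eq:conductor}
\bar\chi(cg'^j)\geq j\theta-a\qquad\text{for all }j\geq1.
\end{equation}

\emph{Step 2.} Let $\chi'=\bar\chi_c$ be as in \eqref{eq:localize}. The left side
of \eqref{eq:conductor} is at most $\bar\chi(c)+j\chi'(g')$, so
$\chi'(g')\geq\theta$. In other words,
\[
\bar\chi(g)\leq q\chi'(\phi_e(g))+(q-1)a\qquad\text{for all }g\in R.
\]
Apply this to $c^{qj}g$, subtract $qj\bar\chi(c)$, and let $j\to\infty$. We find
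that $\chi'$ is $a$-bounded. The rule $\chi'(g/c^j)=\chi'(g)-j\bar\chi(c)$ extends
it to a homogeneous $a$-bounded order function on $B=R[1/c]$.

\emph{Step 3.} Consider the homogeneous $a$-bounded order functions on $B$ that
are at least $\chi'$, separated or not. The pointwise supremum of a chain of these
is another one, so there is a maximal one $w$. Let $f\in B$ with $w(f)<\infty$.
Then $w_f$ is $a$-bounded, because $\phi_e(f^{qj}g)=f^j\phi_e(g)$. Hence $w_f=w$,
and $w(fg)=w(f)+w(g)$ for all $g$. The proper ideal $w^{-1}(\infty)$ is stable
under every $\phi_e$, so it is zero by Lemma \ref{lem:test}(ii). Therefore $w$
extends to a valuation of $K$. It lies in $\Val_X$ and is $a$-bounded, so
$A(w)\leq a$.
\end{proof}

\begin{corollary}\label{cor:inequality}
Suppose $(X,\Delta)$ is klt. If $\chi$ is a separated $a$-bounded order function
centered at $x$, then there is $w\in\Val_x$ with $\nvol(w)\leq a^n\vol(\chi)$.
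\end{corollary}

\section{Minimizing valuations have no ramification defect}

This section proves the main assertion of Theorem \ref{thm:main}, in a
quantitative form.

\begin{theorem}\label{thm:Abhyankar}
Suppose $(X,\Delta)$ is klt and $v\in\Val_x$ minimizes $\nvol$.
\begin{enumerate}[(i)]
\item If $e_1,\dots,e_M\in R$ are orthogonal over $k$ and
$v(e_i)<qA(v)/(n^2+n)$ for all $i$, then they are orthogonal over $K^q$.
\item $v$ is Abhyankar.
\end{enumerate}
\end{theorem}

We first construct a deformation of an arbitrary $v\in\Val_X$ with $A(v)<\infty$.
Extend $v$ to an algebraically closed field $\bL\supseteq K$ with value group
$\mathbf R$, and let $\cO\subset\bL$ be the valuation ring. On $K\otimes\bL$ let
$\xi_0$ be the tensor product of the two valuations. Explicitly,
\[
\xi_0\Big(\sum e_i\otimes b_i\Big)=\min_i\big(v(e_i)+v(b_i)\big)
\]
whenever the $e_i$ are orthogonal over $k$. The graded ring of $\xi_0$ is a tensor
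product of two domains over an algebraically closed field, hence a domain. So
$\xi_0(fg)=\xi_0(f)+\xi_0(g)$. The multiplication map
$\ev\colon K\otimes\bL\to\bL$ satisfies $\xi_0\leq v\circ\ev$. A $q^{-1}$-linear
map $\psi$ on $K$ extends to $K\otimes\bL$ by
$\psi(g\otimes b)=\psi(g)\otimes b^{1/q}$, and \eqref{eq:norm} holds for $\xi_0$
with the same constant $\|\psi\|_v$.

For $z\in K^\times$ put $\partial z=z\otimes z^{-1}-1$. Then
$\xi_0(\partial z)\geq0$ and $\ev(\partial z)=0$. Given
$z_1,\dots,z_m\in K^\times$ and $\eta>0$, define
\[
\xi(f)=\sup\Big\{\min_\alpha\big(\xi_0(g_\alpha)+|\alpha|\eta\big):
f=\sum_\alpha g_\alpha(\partial z_1)^{\alpha_1}\cdots(\partial z_m)^{\alpha_m}\Big\},
\]
where the sums are finite and $g_\alpha\in K\otimes\bL$. This is an order function
with $\xi_0\leq\xi\leq v\circ\ev$, and $\xi(bf)=v(b)+\xi(f)$ for $b\in\bL$. Write
each $\alpha$ as $q\alpha'+\rho$ with $0\leq\rho_j<q$, and pull the $q$-th powers
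out of $\psi$. Since $|\rho|\leq(q-1)m$, we get
\begin{equation}\label{eq:cost}
\xi(f)\leq q\,\xi(\psi(f))+\|\psi\|_v+(q-1)m\eta .
\end{equation}

To return from $\bL$ to $k$ we pass to an initial filtration, in the spirit of the
degeneration arguments of \cite{LX}.

\begin{proposition}\label{prop:deform}
There is $w\in\Val_X$ with $w\geq v$ on $R$ and $A(w)\leq A(v)+m\eta$ that has the
following property. For every finite dimensional subspace $V\subseteq R$, every
$\cO$-basis $(\varepsilon_i)$ of $V\otimes\cO$ and every $\lambda$,
\begin{equation}\label{eq:dimension}
\dim_k\{g\in V:w(g)\geq\lambda\}\geq\#\{i:\xi(\varepsilon_i)\geq\lambda\}.
\end{equation}
\end{proposition}

\begin{proof}
Choose a $k$-point of the image of $R$ in the residue field of $\cO$, and extend
it to a $k$-valued place of that field. This gives a valuation ring $W$ of $\bL$
with $R\subseteq W\subseteq\cO$ and residue field $k$. After subtracting constants
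from the $t_i$, we may assume that they lie in the maximal ideal of $W$. For
$g\in R$, put
\[
\chi(g)=\sup\{\xi(\hat g):\hat g\in R\otimes W\text{ reduces to }g\}.
\]
Then $\chi\geq v$, and $\chi$ satisfies the two inequalities required of an order
function. The ring $W$ is perfect, so $\phi_e$ preserves $R\otimes W$ and commutes
with reduction. By \eqref{eq:phi} and \eqref{eq:cost}, $\chi$ satisfies Definition
\ref{def:bounded} with $a=A(v)+m\eta$.

We claim that $\chi(g)<\infty$ for $g\neq0$. This also forces $\chi(1)=0$. Let
$\Nm$ be the norm of $K/k(t)$. Choose a monomial $t^\alpha$ occurring in
$\Nm(g)\in k[t]$, and choose $q$ larger than all the $\alpha_i$. Let
$\hat g=\sum g_i\otimes b_i$ be any lift of $g$. With indeterminates $T_i$, the
characteristic polynomial of $\sum g_iT_i$ has coefficients in the normal ring
$k[t,T]$. So its norm lies in $k[t,T]$ and is divisible by $\sum g_iT_i$ in
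$R[T]$. Substituting $T_i=b_i$ gives a multiple $G\in k[t]\otimes W$ of $\hat g$
in $R\otimes W$ that reduces to $\Nm(g)$.

Let $G'=\Phi^e_{dt}(G\prod t_i^{q-1-\alpha_i})$. By \eqref{eq:coefficient},
applied with coefficients in $W$, the constant term of $G'$ is a unit of $W$.
Hence $\ev(G')$ is a unit of $W$, and $\xi(G')\leq0$. Since $\xi\geq0$ on
$R\otimes W$, \eqref{eq:cost} gives
\[
\xi(\hat g)\leq(q-1)\big(A_{dt}(v)+m\eta\big).
\]
This bound is finite and independent of the lift, which proves the claim.

Theorem \ref{thm:domination} now provides $w\geq\chi$ with
$A(w)\leq A(v)+m\eta$. Let $U$ be the $\bL$-span of those $\varepsilon_i$ with
$\xi(\varepsilon_i)\geq\lambda$. Every element of $U\cap(V\otimes W)$ is an
$\cO$-linear combination of them. So $\chi\geq\lambda$ on the specialization of
$U$, and \eqref{eq:dimension} follows.
\end{proof}

The next lemma explains how defect is exploited. A cancellation over $K^q$ gains
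$q\eta$, while the cost in log discrepancy is only $(n+1)\eta$.

\begin{lemma}\label{lem:cancel}
Let $e_1,\dots,e_M\in R$ be orthogonal over $k$ but not over $K^q$. Then there are
$z_1,\dots,z_{n+1}\in K^\times$ and $f\in\sum e_i\otimes\cO$ such that
$\xi_0(f)=v(e_i)$ for some $i$, and
\[
\xi(f)\geq\xi_0(f)+q\eta\qquad\text{for all sufficiently small }\eta>0.
\]
\end{lemma}

\begin{proof}
After discarding some indices, there are $b_i\in K^\times$ such that all the
$b_i^qe_i$ have the same value $\beta$, while $h=\sum b_i^qe_i$ has $v(h)>\beta$.
Rescale so that $\min v(b_i)=0$. Then $\beta$ is one of the $v(e_i)$, and
$f=\sum e_i\otimes b_i^q$ has $\xi_0(f)=\beta$.

Choose $z_1,\dots,z_r$ whose values form a basis of the group generated by the
$v(b_i)$. Each $b_i$ is a Laurent monomial in these times a unit $u_i$ of the
valuation ring. The residues of the $u_i$ generate a field $\kappa$ of some
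transcendence degree $s$ over $k$, and $r+s\leq n$ by Abhyankar's inequality.
Since $k$ is perfect, $\kappa$ is generated by $s+1$ nonzero elements. Let
$z_{r+1},\dots,z_{r+s+1}$ lift them, and set any remaining $z_j$ equal to $1$.

Call $z\in K^\times$ \emph{good} if $\xi(\partial z)\geq\eta$ for all small
$\eta$, or equivalently if $\xi(z\otimes1-1\otimes z)\geq v(z)+\eta$ for all small
$\eta$. The identities
\[
\partial(zz')=(z\otimes z^{-1})\partial z'+\partial z,\qquad
\partial(z^{-1})=-(z^{-1}\otimes z)\partial z
\]
show that the good elements form a group. It contains $k^\times$ and the $z_j$. It
also contains every $z$ with $v(z-1)>0$, since then $\xi_0(\partial z)>0$.
Finally, if $z,z'$ are good units and $z+z'$ is a unit, then $z+z'$ is good. So
the residues of good units, together with $0$, form a field containing $\kappa$,
and every unit with residue in $\kappa$ is good. Thus each $b_i$ is good. Now
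\[
f=h\otimes1+\sum_i(e_i\otimes1)(1\otimes b_i-b_i\otimes1)^q,
\]
and for small $\eta$ every term on the right has $\xi\geq\beta+q\eta$.
\end{proof}

We convert this gain into a loss of volume by filtering by powers of $f$, as in
the proof of the lower bound for $\alpha$-invariants in \cite{FO}. A finitely
presented torsion $\cO$-module has the form $\bigoplus\cO/(b_i)$. Its
\emph{length} $\len=\sum v(b_i)$ is additive in short exact sequences.

\begin{lemma}\label{lem:volume}
Suppose $(X,\Delta)$ is klt and $v\in\Val_x$. Let $0\neq f\in R\otimes\cO$ satisfy
$\xi_0(f)=\beta$ and $\xi(f)\geq\beta+\gamma$, with $\gamma>0$. Then
\[
\nvol(x)\leq\big(A(v)+m\eta\big)^n\,\frac{\beta}{\beta+\gamma}\,\vol(v).
\]
\end{lemma}

\begin{proof}
Put $R'=R\otimes\cO$ and $\tau=\beta+\gamma$. Consider the finitely generated
ideals
\[
M_\lambda=\{g\in R':\xi_0(g)\geq\lambda\},\qquad
M'_\lambda=\sum_{i\geq0}f^iM_{\lambda-i\tau}=M_\lambda+fM'_{\lambda-\tau}.
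\]
Both equal $R'$ for $\lambda\leq0$, and $\xi\geq\lambda$ on $M'_\lambda$. Using an
orthogonal basis of a complement to $\fa_\lambda(v)$, we see that
$\len(R'/M_\lambda)=\int_0^\lambda\ell_v$. Since $\xi_0$ is multiplicative,
multiplication by $f$ embeds $R'/M_{\lambda-\beta}$ in $R'/M_\lambda$. Hence
\[
\len\big(R'/(fR'+M_\lambda)\big)=\int_{\lambda-\beta}^\lambda\ell_v
\leq\beta\,\ell_v(\lambda).
\]
The exact sequences
$R'/M'_{\lambda-\tau}\xrightarrow{\,f\,}R'/M'_\lambda\to R'/(fR'+M_\lambda)\to0$
then give, for $\Lambda>0$,
\begin{equation}\label{eq:length}
\len(R'/M'_\Lambda)\leq\beta\sum_{i\geq0}\ell_v(\Lambda-i\tau)
\leq\beta\,\ell_v(\Lambda)+\frac\beta\tau\int_0^\Lambda\ell_v .
\end{equation}

Let $V$ be a complement to $\fa_\Lambda(v)$ in $R$. By the Smith normal form,
$V\otimes\cO$ has a basis $(\varepsilon_i)$ such that
$M'_\Lambda\cap(V\otimes\cO)$ has a basis $(b_i\varepsilon_i)$. Then
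$\sum v(b_i)=\len(R'/M'_\Lambda)$ and $\xi(\varepsilon_i)\geq\Lambda-v(b_i)$. Take
$w$ from Proposition \ref{prop:deform}. Since $w\geq v$, we have $w\in\Val_x$, and
\eqref{eq:dimension} gives
$\ell_w(\lambda)\leq\#\{i:v(b_i)>\Lambda-\lambda\}$ for $\lambda\leq\Lambda$.
Therefore
\[
\int_0^\Lambda\ell_w\leq\sum_iv(b_i)=\len(R'/M'_\Lambda).
\]
Combine this with \eqref{eq:length}, divide by $\Lambda^{n+1}$ and let
$\Lambda\to\infty$. We obtain $\vol(w)\leq(\beta/\tau)\vol(v)$, and the lemma
follows from $\nvol(x)\leq\nvol(w)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Abhyankar}]
By Proposition \ref{prop:positive}, $A(v)$ and $\vol(v)$ are finite and positive.

(i) Suppose the $e_i$ are not orthogonal over $K^q$. Take $f$ from Lemma
\ref{lem:cancel}, so that $\beta=\xi_0(f)<qA(v)/(n^2+n)$. Since $v$ is a
minimizer, Lemma \ref{lem:volume} gives
\[
\beta+q\eta\leq\beta\Big(1+\frac{(n+1)\eta}{A(v)}\Big)^n
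\]
for all small $\eta>0$. Comparing derivatives at $\eta=0$ yields
$q\leq\beta n(n+1)/A(v)$, a contradiction.

(ii) Let $\lambda=qA(v)/(n^2+n)$, and apply (i) to a $k$-orthogonal basis of a
complement to $\fa_\lambda(v)$. This produces $\ell_v(\lambda)$ elements that are
orthogonal over $K^q$. Since $\vol(v)>0$, Corollary \ref{cor:count} applies.
\end{proof}

\subsection{Stability thresholds}\label{sec:delta}
Let $(Y,\Delta)$ be a projective pair of dimension $n$ with an ample line bundle
$H$. Put $V_j=H^0(Y,H^j)$ and $N_j=\dim V_j$. For a valuation $v$ of $k(Y)$, let
$\Sigma_j(v)$ be the sum of the values of $v$ on a $k$-orthogonal basis of $V_j$,
computed in a trivialization of $H$ at the center of $v$. Following \cite{BJ}, set
\[
S(v)=\limsup_j\frac{\Sigma_j(v)}{jN_j},\qquad
\delta(Y,\Delta;H)=\inf_v\frac{A(v)}{S(v)},
\]
where $v$ runs over the nontrivial valuations with $A(v)<\infty$.

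\begin{theorem}\label{thm:delta}
If $\delta=\delta(Y,\Delta;H)$ is positive, then every valuation $v$ attaining the
infimum is Abhyankar.
\end{theorem}

\begin{proof}
Choose an affine neighborhood $X=\Spec R$ of the center of $v$ on which $H$ and a
multiple of $K_Y+\Delta$ are trivial. Then $V_j\subseteq R$. We claim that for
$1\leq d<q\delta/(n+1)^2$, a $k$-orthogonal basis of $V_d$ is orthogonal over
$K^q$. As $N_d$ grows like $d^n$, the theorem then follows from Corollary
\ref{cor:count}.

Suppose the claim fails. Take $f\in V_d\otimes\bL$ and a small $\eta$ from Lemma
\ref{lem:cancel}, and rescale $f$ so that $\xi_0(f)=0$. Choose $\pi\in\cO$ with
$v(\pi)=q\eta$. Consider the lattices
\[
V_j\otimes\cO\ \subseteq\ M_j=\{g\in V_j\otimes\bL:\xi_0(g)\geq0\}\ \subseteq\
M_j'=\sum_{i\geq0}(f/\pi)^iM_{j-id}.
\]
The first inclusion has colength $\Sigma_j(v)$. Since $\xi_0$ is multiplicative,
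the $f^iM_{j-id}$ form a flag of direct summands of $M_j$. So the second inclusion
has colength $q\eta\sum_{i\geq1}N_{j-id}$. We have $\xi\geq0$ on $M'_j$. By the
Smith normal form, $V_j\otimes\cO$ therefore has a basis whose $\xi$-values add up
to at least the sum of these two colengths.

Take $w$ from Proposition \ref{prop:deform}. Integrating \eqref{eq:dimension} over
$\lambda\geq0$ gives
$\Sigma_j(w)\geq\Sigma_j(v)+q\eta\sum_{i\geq1}N_{j-id}$. Hence
$S(w)\geq S(v)+q\eta/((n+1)d)$, and
\[
A(v)+(n+1)\eta\geq A(w)\geq\delta S(w)\geq A(v)+\frac{\delta q\eta}{(n+1)d}.
\]
This contradicts the bound on $d$.
\end{proof}

\section{Existence and uniqueness of the minimizer}

It remains to prove the first two parts of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:exist-unique}
If $(X,\Delta)$ is klt, then there is exactly one $v\in\Val_x$ with $A(v)=1$ and
$\nvol(v)=\nvol(x)$.
\end{theorem}

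We need two uniform estimates. The first replaces Li's properness estimate
\cite{Li}.

\begin{lemma}\label{lem:proper}
Suppose $(X,\Delta)$ is klt. If $v\in\Val_x$ has $A(v)=1$ and
$\vol(v)\leq2\nvol(x)$, then $v\geq2^{-n-1}$ on $\m$.
\end{lemma}

\begin{proof}
Let $0\neq g\in\m$. Apply Lemma \ref{lem:volume} with $m=1$, $z_1=g$,
$\eta=\gamma=1$ and $f=g\otimes1-1\otimes g$, so that $\beta=v(g)$. It gives
$\nvol(x)\leq2^{n+1}v(g)\nvol(x)$.
\end{proof}

The second adapts Tucker's uniform convergence argument \cite{Tucker}, using the
pairing of \cite[Lemma 4.3]{DS26}.

\begin{lemma}\label{lem:uniform}
For each $\epsilon>0$ there is a constant $C$ such that
\[
\big|n!\,\ell_v(\lambda)/\lambda^n-\vol(v)\big|\leq C/\lambda
\]
for all $\lambda\geq1$ and all $v\in\Val_x$ with $A(v)\leq1$ and $v\geq\epsilon$
on $\m$.
\end{lemma}

\begin{proof}
Fix a basis $e_1,\dots,e_{p^n}\in R$ of $K$ over $K^p$, and a nonzero
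$g\in\m^{\lceil1/\epsilon\rceil}$. Consider the $R$-linear maps
\[
R^{p^n}\to F_*R,\quad(r_i)\mapsto\sum r_i^pe_i,\qquad\text{and}\qquad
F_*R\to R^{p^n},\quad h\mapsto\big(g\,\Phi(e_ih)\big)_i .
\]
They do not depend on $v$. Their cokernels are torsion, the second because the
pairing $\Phi(hh')$ is nondegenerate. Write $\fa_\lambda=\fa_\lambda(v)$. The
first map sends $\fa_\lambda^{\oplus p^n}$ into $F_*\fa_{p\lambda}$. The second
sends $F_*\fa_{p\lambda}$ into $\fa_\lambda^{\oplus p^n}$, by \eqref{eq:norm} and
because $A_\omega(v)\leq1\leq v(g)$.

The induced maps between $(R/\fa_\lambda)^{p^n}$ and $F_*(R/\fa_{p\lambda})$ have
cokernels that are quotients of fixed torsion modules and are killed by
$\m^{\lceil\lambda/\epsilon\rceil}$. Hence
$|\ell_v(p\lambda)-p^n\ell_v(\lambda)|\leq C'\lambda^{n-1}$, with $C'$ independent
of $v$. Divide by $(p\lambda)^n$ and sum over $\lambda,p\lambda,p^2\lambda,\dots$.
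\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist-unique}]
\emph{Existence.} Choose $v_j\in\Val_x$ with $A(v_j)=1$ and
$\vol(v_j)\to\nvol(x)$. By Lemma \ref{lem:proper}, we may assume that
$v_j\geq\epsilon=2^{-n-1}$ on $\m$. Fix a nonprincipal ultrafilter, let $k^*$ be
the ultrapower of $k$, and choose a valuation ring $W\supseteq k$ of $k^*$ with
residue field $k$.

An element of $R\otimes k^*$ is represented by a sequence $(g_j)$ in a finite
dimensional subspace of $R$. Let $I^*_\lambda$ consist of the elements with
$v_j(g_j)\geq\lambda$ for almost all $j$, and let $I_\lambda\subseteq R$ be the
reduction of $I_\lambda^*\cap(R\otimes W)$. For $\lambda>0$ these ideals contain
$\m^{\lceil\lambda/\epsilon\rceil}$. Since specialization preserves dimension,
$\dim_kR/I_\lambda=\ell_{v_j}(\lambda)$ for almost all $j$. We have
$I_\lambda I_{\lambda'}\subseteq I_{\lambda+\lambda'}$, and
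$\phi_e(I_\lambda)\subseteq I_{(\lambda-q+1)/q}$ because $W$ is perfect.

Thus $\chi(g)=\sup\{\lambda:g\in I_\lambda\}$ is a $1$-bounded order function
centered at $x$, with $I_\lambda\subseteq\fa_\lambda(\chi)\subseteq I_{\lambda-1}$.
Lemma \ref{lem:uniform} gives $\vol(\chi)=\nvol(x)$. This is positive, so $\chi$
is separated by Lemma \ref{lem:Chevalley}. Corollary \ref{cor:inequality} now
produces a minimizer.

\emph{Uniqueness.} Let $v,v'$ be minimizers with $A(v)=A(v')=1$. Define
\[
I_\lambda=\sum_{s+s'=2\lambda}\fa_s(v)\cap\fa_{s'}(v'),\qquad
\chi(g)=\sup\{\lambda:g\in I_\lambda\}.
\]
Checking each summand shows that $\chi$ is a $1$-bounded order function centered
at $x$. It is separated by Lemma \ref{lem:Chevalley}, since
$I_\lambda\subseteq\fa_\lambda(v)+\fa_\lambda(v')$. By Corollary
\ref{cor:inequality}, $\vol(\chi)\geq\nvol(x)$.

Suppose $v\neq v'$, say $v(g)<v'(g)$ for some $g\in R$. Put
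$\epsilon=(v'(g)-v(g))/2$, and let $\Lambda=jv'(g)$ with $j$ large. Choose a basis
of $R/(\fa_{2\Lambda}(v)\cap\fa_{2\Lambda}(v'))$ adapted to both filtrations. Let
$s_i,s_i'$ be the values of $v,v'$ on its members, truncated at $2\Lambda$. For
$\lambda\leq\Lambda$,
\[
\ell_v(\lambda)=\#\{i:s_i<\lambda\},\quad
\ell_{v'}(\lambda)=\#\{i:s_i'<\lambda\},\quad
\ell_\chi(\lambda)\leq\#\{i:s_i+s_i'<2\lambda\}.
\]
For the convex function $\theta(s)=\max\{\Lambda-s,0\}^2$, it follows that
\begin{equation}\label{eq:convex}
\sum_i\Big(\frac{\theta(s_i)+\theta(s_i')}2-\theta\Big(\frac{s_i+s_i'}2\Big)\Big)
\leq\int_0^\Lambda(\Lambda-\lambda)
\big(\ell_v+\ell_{v'}-2\ell_\chi\big)(\lambda)\,d\lambda .
\end{equation}
Since $\vol(\chi)\geq\vol(v)=\vol(v')$, the right side is at most $o(j^{n+2})$.
Every term on the left is nonnegative.

The ideal $g^jR$ lies in $\fa_\Lambda(v')$, and its image in
$R/\fa_{\Lambda-j\epsilon}(v)$ has dimension $\ell_v(j\epsilon)$. So at least
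$\ell_v(j\epsilon)$ indices satisfy $s_i'\geq\Lambda$ and
$s_i<\Lambda-j\epsilon$. Each of them contributes at least $(j\epsilon)^2/4$ to
\eqref{eq:convex}. As $\vol(v)>0$, the left side is at least a positive multiple
of $j^{n+2}$, a contradiction.
\end{proof}

Finally, $\nvol(x)$ agrees with the invariant defined using only the usual log
discrepancies of divisors. This is the one proof in which we use local
uniformization.

\begin{corollary}
If $(X,\Delta)$ is klt, then $\nvol(x)$ is the infimum of $\nvol(\ord_E)$ over the
prime divisors $E$ over $X$ with center $x$.
\end{corollary}

\begin{proof}
The minimizer $v$ is Abhyankar and $k$ is perfect. By \cite[Theorem 1.1]{KK}, $v$
is monomial in regular parameters $y_1,\dots,y_r$ of a regular local ring
$B\supseteq R$ that is essentially of finite type over $k$ and has fraction field
$K$. Let $y_{r+1},\dots,y_n$ lift a separating transcendence basis of the residue
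field of $B$, and put $\omega_0=\bigwedge dy_i/y_i$.

For a monomial valuation $w$ with positive weights on $y_1,\dots,y_r$, the
$y^\alpha$ with $0\leq\alpha_i<p$ are orthogonal over $K^p$. Thus
$A(w)=w(\omega/\omega_0)+w(u)/N$, which is continuous in the weights. Take
rational weights decreasing to those of $v$. The resulting valuations are
divisorial and satisfy $w\geq v$ on $R$. So $\vol(w)\leq\vol(v)$, while
$A(w)\to A(v)$.
\end{proof}

\end{document}
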